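\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assume}[thm]{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Multidimensional variational wave equation with noise]
{Global regularity for the variational wave equation with transport noise in two and three dimensions}
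\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that transport noise prevents blow-up in the inviscid variational wave equation on $\T^2$ and $\T^3$. The noise acts on the velocity through any smooth divergence-free vector fields that span at every point. It may be arbitrarily weak, and it conserves energy along each path. Data of any size in $H^2\times H^1$ give a unique global pathwise solution, which is the strong limit of its viscous approximations and is smooth if the data are. In three dimensions, where the energy is supercritical, we assume that the wave speed has finite total variation. Without this assumption we prove that wave-breaking does not occur: a solution is regular as long as it is bounded. The three-dimensional proof combines a non-concentration estimate for the kinetic energy with a pathwise argument in Morrey spaces.
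\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Background}
We study the variational wave equation with transport noise on the torus $\T^d=\R^d/\mathbb{Z}^d$, for $d=2$ and $d=3$.

Let $a$ be a smooth function on $\R$ whose values are positive definite symmetric $d\times d$ matrices, and write $a[\xi,\eta]:=a\xi\cdot\eta$. The deterministic equation is
\begin{equation}\label{eq:det}
\pd_{tt}^2u=\Nl(u),\qquad
\Nl(u):=\dv\big(a(u)\nabla u\big)-\tfrac12a'(u)[\nabla u,\nabla u],
\end{equation}
where $u$ is scalar. Smooth solutions conserve the energy
$$
E(u,v):=\frac12\int_{\T^d}v^2+a(u)[\nabla u,\nabla u]\,\d x,\qquad v=\pd_tu.
$$
The choice $a=c^2I$ gives the familiar form $\pd_{tt}^2u=c(u)\dv(c(u)\nabla u)$ with wave speed $c$. The choice
\begin{equation}\label{eq:nematic}
a(u)=\alpha_1\,n^\perp\otimes n^\perp+\alpha_2\,n\otimes n,\qquad n=(\cos u,\sin u),\quad \alpha_1,\alpha_2>0,
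\end{equation}
describes a planar nematic director field with Oseen--Frank energy in two dimensions \cite{AH,AK,HS}. The rescaling $u(\lambda t,\lambda x)$ multiplies the energy by $\lambda^{2-d}$. Thus \eqref{eq:det} is energy-critical for $d=2$ and supercritical for $d=3$.

Smooth solutions of \eqref{eq:det} can exhibit wave-breaking, in which $u$ stays bounded and its derivatives blow up. Glassey, Hunter and Zheng \cite{GHZ} proved this for plane waves whenever $c$ is non-constant. Spherically symmetric solutions can also blow up \cite{HW}. In one dimension there are global conservative solutions \cite{BCZ,BZ} and, for monotone $c$, global dissipative solutions \cite{BH,ZZ1,ZZ2}. These theories use the two families of characteristics. Much less is known in higher dimensions; see \cite{DCL} for almost global existence with small data.

The stochastic theory has so far been one-dimensional. For additive noise, Guelmame and Vovelle \cite{GV} showed that blow-up persists and constructed dissipative martingale solutions. Pang \cite{Pang} introduced transport noise acting on the velocity. He proved pathwise well-posedness of a viscous regularisation as a first step towards weak solutions of the inviscid equation, and noted that in several dimensions even the viscous, spherically symmetric problem was open.

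We consider the multidimensional version of his model:
\begin{equation}\label{eq:strat}
\d u=v\,\d t,\qquad
\d v=\big(\Nl(u)+\nu\Delta v\big)\,\d t+\sum_{k=1}^m\sigma_k\cdot\nabla v\circ\d W_k.
\end{equation}
Here $W_1,\dots,W_m$ are independent Brownian motions and $\nu\in[0,1]$. The case of main interest is $\nu=0$.

\begin{assume}\label{as:sigma}
The vector fields $\sigma_k$ are smooth and divergence-free, and $\sigma_1(x),\dots,\sigma_m(x)$ span $\R^d$ at each $x\in\T^d$.
\end{assume}

\begin{assume}\label{as:a}
There is a $\kappa>1$ such that $\kappa^{-1}I\le a\le\kappa I$ and $|a'|+|a''|\le\kappa$. If $d=3$, then also
\begin{equation}\label{eq:BV}
\int_\R|a'(\xi)|\,\d\xi<\infty.
\end{equation}
\end{assume}

Assumption \ref{as:sigma} allows $\sigma_k=\delta e_k$, $k=1,\dots,d$, for any $\delta>0$. Assumption \ref{as:a} allows the nematic coefficient \eqref{eq:nematic} in two dimensions. Condition \eqref{eq:BV} holds for $a=c^2I$ whenever $c$ is bounded and monotone, as in the one-dimensional dissipative theory.

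Set $\Hs^s:=H^{s+1}(\T^d)\times H^s(\T^d)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $d\in\{2,3\}$ and let Assumptions \ref{as:sigma} and \ref{as:a} hold. For every $\nu\in[0,1]$ and every $U^0=(u^0,v^0)\in\Hs^1$, equation \eqref{eq:strat} has a unique global pathwise solution $U=(u,v)$, with paths in $C([0,\infty);\Hs^1)$. Moreover:
\begin{itemize}
\item[(i)] If $U^0$ is smooth, then a.s.\ $U\in C([0,\infty);\Hs^s)$ for every $s$.
\item[(ii)] Almost surely, for all $t\ge0$,
\begin{equation}\label{eq:energy}
E(U(t))+\nu\int_0^t\|\nabla v\|_{L^2}^2\,\d t'=E(U^0).
\end{equation}
\item[(iii)] If $\nu_n\to\nu$ in $[0,1]$ and $U_n^0\to U^0$ in $\Hs^1$, then the corresponding solutions converge to $U$ in $C([0,T];\Hs^1)$ in probability, for every $T$. In particular, the viscous solutions converge strongly to the inviscid one.
\end{itemize}
\end{thm}

Theorem \ref{thm:main} excludes wave-breaking for every coefficient, including those that violate Assumption \ref{as:a}.

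\begin{thm}\label{thm:nobreak}
Let $d\in\{2,3\}$, let Assumption \ref{as:sigma} hold, and let $a$ be any smooth positive definite coefficient. For $\nu\in[0,1]$ and $U^0\in\Hs^1$, equation \eqref{eq:strat} has a unique maximal pathwise solution on an interval $[0,\tau)$. It is smooth in $x$ if $U^0$ is, and
$$
\limsup_{t\uparrow\tau}\|u(t)\|_{L^\infty}=\infty\qquad\text{a.s.\ on }\{\tau<\infty\}.
$$
\end{thm}

We know of no earlier theorem giving global regular solutions of the multidimensional variational wave equation for large data, with or without noise. For the periodic coefficients of nematic theory in three dimensions we obtain only Theorem \ref{thm:nobreak}. Whether $u$ can become unbounded in that case is left open, as is the case $d\ge4$.

\subsection{Noise and viscosity}
Transport noise regularises linear transport equations \cite{FGP}, but it does not prevent singularities in the Burgers or Hunter--Saxton equations \cite{ABT,HKP}. For the three-dimensional Navier--Stokes equations, a suitably chosen transport noise suppresses blow-up with high probability \cite{Agr,FL}. Almost sure results are available for noise that grows nonlinearly with the solution; see \cite{Bag}. In Theorem \ref{thm:main} the noise is linear and fixed in advance, and the conclusion holds with probability one for all data.

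The closest multidimensional work is that of Liu and Luo \cite{LL}. They apply the same type of noise to a semilinear wave equation with a globally Lipschitz nonlinearity. They construct martingale solutions, and show that the It\^o correction survives as a strong damping in a scaling limit. We take no scaling limit, and by \eqref{eq:energy} nothing is dissipated when $\nu=0$.

Heuristically, our mechanism is the motion of $v$ relative to $u$. For constant $\sigma_k$, the Fourier mode of $v$ at frequency $\xi$ acquires a Brownian phase whose time integral is of size $|\xi|^{-1}$. So $u=u^0+\int v\,\d t$ gains a derivative without the help of wave propagation. Since the noise does not move $u$, no change of frame removes this effect.

\begin{rem}
The spanning condition cannot simply be omitted. If every $\sigma_k$ is orthogonal to $e_1$, solutions depending only on $x_1$ do not feel the noise. The blow-up examples of \cite{GHZ}, which fit on the torus after rescaling, then persist for $\nu=0$.
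\end{rem}

\begin{rem}
The viscosity in \eqref{eq:strat} acts on $v$ alone, whereas that of \cite{Pang} acts on both Riemann invariants. For fixed $\nu>0$ our proofs do not use the spanning condition. They therefore also give global regularity for the deterministic equation $\pd_{tt}^2u-\nu\Delta\pd_tu=\Nl(u)$ under Assumption \ref{as:a}, with no symmetry assumption.
\end{rem}

\subsection{Strategy and outline of paper}
Define
$$
L_k:=\sigma_k\cdot\nabla,\qquad
\A:=1-\nu\Delta-\frac12\sum_kL_k^2=1-\dv(\Sigma\nabla),\qquad G:=\A^{-1},
$$
where $\Sigma:=\nu I+\frac12\sum_k\sigma_k\otimes\sigma_k$. By Assumption \ref{as:sigma}, $\A$ is elliptic, uniformly in $\nu\in[0,1]$. The It\^o form of \eqref{eq:strat} is
\begin{equation}\label{eq:ito}
\d u=v\,\d t,\qquad
\d v=\big(\Nl(u)+v-\A v\big)\,\d t+\sum_kL_kv\,\d W_k.
\end{equation}
Applying $G$ to the second equation expresses $v\,\d t$ through more regular quantities. This is a version of the It\^o--Tanaka trick \cite{FGP}, and is analogous to a transformation of Andrews \cite{And} and Pego \cite{Peg} in viscoelasticity.

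In Section \ref{sec:energy} we use this identity to correct the Sobolev energies, in the manner of a normal form \cite{Sha}. The corrected energies lose no derivatives. In two dimensions they can be controlled by the conserved energy.

Section \ref{sec:apriori} contains the two estimates needed in three dimensions. We write
\begin{equation}\label{eq:reduced}
u(t)=Z(t)+\int_0^tG\Nl(u)\,\d t',
\end{equation}
where $Z$ contains the stochastic integral. The first estimate is of Morawetz type \cite{Mor}. It shows that kinetic energy cannot stay concentrated near a point, so that $Z$ is subcritical although the energy is not.

The second estimate is pathwise and controls the quadratic term $a'(u)[\nabla u,\nabla u]$ in \eqref{eq:reduced}. Under \eqref{eq:BV}, an integration by parts bounds this term linearly in $L^1$ by second derivatives; similar inequalities appear in \cite{KP}. Singular integrals are unbounded on $L^1$, so we work in Morrey spaces based on $L^{1+\ep}$ and decrease $\ep$ as time advances. This use of the exponent is modelled on Yudovich's argument \cite{Yud}.

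In Section \ref{sec:existence} we prove uniqueness, construct viscous solutions and let $\nu\downarrow0$. Section \ref{sec:breaking} derives Theorem \ref{thm:nobreak}.

\subsection{Definitions of solutions}
We fix a stochastic basis satisfying the usual conditions and carrying $W_1,\dots,W_m$. Initial data are deterministic.

\begin{defin}\label{def:sol}
Let $\theta$ be a bounded stopping time. A \emph{pathwise solution on $[0,\theta]$} is an adapted process $(u,v)$ with paths in $C([0,\theta];\Hs^1)$ that satisfies the time-integrated form of \eqref{eq:ito} in $H^1\times H^{-1}$. It is \emph{$s$-regular} if a.s.\ $(u,v)\in C([0,\theta];\Hs^s)$ and $v\in L^2(0,\theta;H^{s+1})$.

A process is a solution on $[0,\tau)$ if it is a solution on $[0,\theta_n]$ for some bounded stopping times $\theta_n\uparrow\tau$. It is \emph{global} if $\tau=\infty$ a.s.
\end{defin}

We write $J:=(1-\Delta)^{1/2}$, $\|f\|_s:=\|J^sf\|_{L^2}$ and $\langle f,g\rangle_s:=\langle J^sf,J^sg\rangle_{L^2}$. The last symbol also denotes the pairing of $H^{s+r}$ with $H^{s-r}$. Distances $|x-y|$ and balls $B_r(x)$ refer to the metric of the torus. Assumptions \ref{as:sigma} and \ref{as:a} are in force in Sections \ref{sec:energy}--\ref{sec:existence}. Constants may depend on $a$ and the $\sigma_k$, and are independent of $\nu$ unless we say otherwise.

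\section{Corrected energy estimates}\label{sec:energy}

\subsection{The linear operators}
The operator $G$ is a symmetric pseudo-differential operator of order $-2$, with symbol bounds uniform in $\nu\in[0,1]$. We use the following standard consequences (see \cite[Chapter 7]{Tay} and \cite[Chapters I and VI]{Ste}).
\begin{itemize}
\item[(G1)] $G:H^s\to H^{s+2}$ is bounded for every $s\in\R$.
\item[(G2)] For $d=3$, its kernel satisfies $|\pd_x^\alpha\pd_y^{\alpha'}G(x,y)|\le C|x-y|^{-1-|\alpha|-|\alpha'|}$ for $x\ne y$ and $|\alpha|+|\alpha'|\le2$.
\item[(G3)] $D^2G$ and $\nabla G\dv$ are bounded on $L^p$ for $1<p<\infty$, and are of weak type $(1,1)$. By interpolation, their norms are at most $C/(p-1)$ for $1<p\le2$.
\end{itemize}
The next lemma is the usual double commutator cancellation for transport noise.

\begin{lem}\label{lem:comm}
For $s\in\R$ and $\psi\in H^{s+1}$, we have $|\langle L_k\psi,\psi\rangle_s|\le C\|\psi\|_s^2$ and
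$$
r_s(\psi):=2\langle\psi-\A\psi,\psi\rangle_s+\sum_k\|L_k\psi\|_s^2\le C\|\psi\|_s^2-2\nu\|\nabla\psi\|_s^2.
$$
\end{lem}

\begin{proof}
Set $S:=J^sL_kJ^{-s}$ and $g:=J^s\psi$. The operator $S-L_k$ has order zero and $L_k$ is skew-symmetric, so $P:=S+S^*$ has order zero. We have $2\langle L_k\psi,\psi\rangle_s=\langle Pg,g\rangle_0$ and
$$
\langle L_k^2\psi,\psi\rangle_s+\|L_k\psi\|_s^2=\langle PSg,g\rangle_0=\tfrac12\big\langle(PS-SP+P^2)g,g\big\rangle_0.
$$
The commutator $PS-SP$ also has order zero. Sum over $k$ and add the viscous term.
\end{proof}

\subsection{The nonlinearity}
Differentiating the potential energy twice gives the symmetric form
\begin{equation}\label{eq:hessian}
\begin{aligned}
\langle\Nl'(u)\phi,\zeta\rangle_0=-\int_{\T^d}\Big(&a(u)[\nabla\phi,\nabla\zeta]+a'(u)[\nabla u,\phi\nabla\zeta+\zeta\nabla\phi]\\
&+\tfrac12a''(u)[\nabla u,\nabla u]\,\phi\zeta\Big)\,\d x.
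\end{aligned}
\end{equation}
Hence, with $C$ depending only on $\kappa$,
\begin{equation}\label{eq:hessbound}
|\langle\Nl'(u)\phi,\zeta\rangle_0|\le C\big(\|\nabla\phi\|_0+\|\phi\nabla u\|_0\big)\big(\|\nabla\zeta\|_0+\|\zeta\nabla u\|_0\big).
\end{equation}

\begin{lem}\label{lem:N}
\begin{itemize}
\item[(i)] For each integer $j\ge2$, $\Nl\in C^1(H^j;H^{j-2})$. If $\|u\|_j\le K$, then
$$
\|\Nl'(u)\phi\|_{j-2}\le C_K\|\phi\|_j,\qquad\|\Nl(u)\|_{j-1}\le C_K\|u\|_{j+1}.
$$
\item[(ii)] If $s\in\{0,1\}$ and $u_1,u_2$ have $H^2$ norms at most $K$, then
\begin{align*}
\|\Nl'(u_1)\phi\|_{s-2}&\le C_K\|\phi\|_s,\\
\|(\Nl'(u_1)-\Nl'(u_2))\phi\|_{s-2}&\le C_K\|u_1-u_2\|_{s+1}\|\phi\|_1.
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
Write $\Nl(u)=a(u):D^2u+\frac12a'(u)[\nabla u,\nabla u]$. Since $d\le3$ and $j\ge2$, composition with a smooth function is a smooth map of $H^j$ to itself, with derivatives bounded on bounded sets. Also, multiplication is bounded from $H^j\times H^{j-2}$ and from $H^{j-1}\times H^{j-1}$ to $H^{j-2}$. This gives the differentiability and the first bound in (i). The second bound follows from $\Nl(0)=0$ and $\pd_i\Nl(u)=\Nl'(u)\pd_iu$.

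For $s=1$, the first bound in (ii) follows from \eqref{eq:hessbound} and $H^1\hookrightarrow L^6$. For $s=0$ it is dual to the first bound in (i) with $j=2$.

For the last bound, differentiate \eqref{eq:hessian} in $u$. The result is a symmetric trilinear form in $(\phi_1,\phi_2,\phi_3)$. Its integrand is bounded by $C_K$ times a sum over permutations of
$$
|\phi_1||\nabla\phi_2||\nabla\phi_3|+|\nabla u||\phi_1||\phi_2||\nabla\phi_3|+|\nabla u|^2|\phi_1||\phi_2||\phi_3|.
$$
By H\"older's inequality and the embeddings $H^1\hookrightarrow L^6$ and $H^2\hookrightarrow L^\infty\cap W^{1,6}$, the form is bounded on $H^1\times H^1\times H^2$. Integrate along the segment from $u_2$ to $u_1$. The $H^2$ norm is placed on $u_1-u_2$ if $s=1$, and on the test function if $s=0$.
\end{proof}

\subsection{The corrected energy}
We shall apply the following estimate both to solutions and to differences of solutions.

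\begin{prop}\label{prop:corrected}
Let $s\ge0$ be an integer and $\theta\le T$ a stopping time. Let $(\phi,\psi)$, $f$ and $h$ be progressively measurable on $[0,\theta]$, and suppose that a.s.
\begin{gather*}
(\phi,\psi)\in C([0,\theta];\Hs^s),\qquad\psi\in L^2(0,\theta;H^{s+1}),\\
f\in W^{1,2}(0,\theta;H^{s-1}),\qquad h\in L^2(0,\theta;H^s),\\
\d\phi=\psi\,\d t,\qquad\d\psi=(f+h+\psi-\A\psi)\,\d t+\sum_kL_k\psi\,\d W_k.
\end{gather*}
Set $Y:=\|\phi\|_{s+1}^2+\|\psi\|_s^2$. Assume that, for a constant $\Lambda$,
\begin{equation}\label{eq:hyp}
\|f\|_{s-1}^2+|\langle G\psi,\pd_tf\rangle_s|\le\Lambda Y\qquad\text{a.e.\ on }[0,\theta].
\end{equation}
Then, with $C$ depending on $s$, $T$ and $\Lambda$,
$$
\Ex\sup_{[0,\theta]}Y\le C\,\Ex\Big(Y(0)+\int_0^\theta\|h\|_s^2\,\d t\Big).
$$
\end{prop}

\begin{rem}\label{rem:hyp}
By (G1), $|\langle G\psi,\pd_tf\rangle_s|\le C\|\psi\|_s\|\pd_tf\|_{s-2}$. So \eqref{eq:hyp} holds if $\|f\|_{s-1}+\|\pd_tf\|_{s-2}\le CY^{1/2}$.
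\end{rem}

\begin{proof}
Set $\Phi:=f+J^2\phi$, so that $\|\Phi\|_{s-1}\le CY^{1/2}$. The It\^o formula for the square of the norm \cite[Theorem 4.2.5]{LR}, in the triple $H^{s+1}\subset H^s\subset H^{s-1}$, gives
$$
\d Y=\big(2\langle\psi,\Phi\rangle_s+2\langle\psi,h\rangle_s+r_s(\psi)\big)\,\d t+2\sum_k\langle L_k\psi,\psi\rangle_s\,\d W_k.
$$
Only the first drift term loses a derivative. To remove it, note that $G\psi$ is an It\^o process in $H^{s+1}$ with drift $G(f+h+\psi)-\psi$, while $\Phi$ is absolutely continuous in $H^{s-1}$. The product rule gives
\begin{align*}
\d\langle G\psi,\Phi\rangle_s={}&\Big(-\langle\psi,\Phi\rangle_s+\langle G(f+h+\psi),\Phi\rangle_s+\langle G\psi,\pd_tf+J^2\psi\rangle_s\Big)\,\d t\\
&+\sum_k\langle GL_k\psi,\Phi\rangle_s\,\d W_k.
\end{align*}
By (G1),
\begin{equation}\label{eq:Gpair}
|\langle Gg,\Phi\rangle_s|\le C\|g\|_{s-1}Y^{1/2},\qquad|\langle G\psi,J^2\psi\rangle_s|\le CY.
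\end{equation}
We can therefore choose a constant $\Lambda'$ so that
$$
\mathcal{E}:=Y+2\langle G\psi,\Phi\rangle_s+\Lambda'\|\psi\|_{s-1}^2
$$
satisfies $\frac12Y\le\mathcal{E}\le CY$. The last term obeys
$$
\d\|\psi\|_{s-1}^2=\big(2\langle\psi,f+h\rangle_{s-1}+r_{s-1}(\psi)\big)\,\d t+2\sum_k\langle L_k\psi,\psi\rangle_{s-1}\,\d W_k.
$$
The terms $\langle\psi,\Phi\rangle_s$ cancel in $\d\mathcal{E}$. By Lemma \ref{lem:comm}, \eqref{eq:hyp} and \eqref{eq:Gpair}, what remains satisfies
$$
\d\mathcal{E}\le C\big(\mathcal{E}+\|h\|_s^2\big)\,\d t+\sum_kb_k\,\d W_k,\qquad|b_k|\le C\mathcal{E}.
$$
Stop the process so that $\mathcal{E}$ is bounded. By the Burkholder--Davis--Gundy (BDG) inequality and Young's inequality, the expected supremum of the martingale is at most $\frac12\Ex\sup\mathcal{E}+C\,\Ex\int\mathcal{E}\,\d t$. Gronwall's inequality and monotone convergence complete the proof.
\end{proof}

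\section{A priori estimates}\label{sec:apriori}

In this section, $U=(u,v)$ is an $s$-regular solution on $[0,\theta]$, where $s\ge4$ is an integer and $\theta\le T$. In particular, $u$ and $v$ are $C^2$ in $x$, and It\^o's formula may be applied pointwise. We seek bounds that are independent of $\theta$ and $\nu$.

\subsection{The local energy balance}
Let $e:=\frac12v^2+\frac12a(u)[\nabla u,\nabla u]$. Direct calculation gives
\begin{gather*}
v\Nl(u)+\tfrac12\pd_t\big(a(u)[\nabla u,\nabla u]\big)=\dv\big(v\,a(u)\nabla u\big),\\
v\,(1-\A)v+\tfrac12\sum_k(L_kv)^2=\tfrac12(1-\A)(v^2)-\nu|\nabla v|^2.
\end{gather*}
Hence, by It\^o's formula,
\begin{equation}\label{eq:local}
\d e=\Big(\dv\big(v\,a(u)\nabla u\big)+\tfrac12(1-\A)(v^2)-\nu|\nabla v|^2\Big)\,\d t+\frac12\sum_k\dv(\sigma_kv^2)\,\d W_k.
\end{equation}
Integration over $\T^d$ yields \eqref{eq:energy} on $[0,\theta]$. Since also $\pd_tu=v$, we have a.s.
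\begin{equation}\label{eq:ebound}
\sup_{[0,\theta]}\big(\|u\|_1^2+\|v\|_0^2\big)+\nu\int_0^\theta\|\nabla v\|_0^2\,\d t\le C,
\end{equation}
where $C$ is deterministic and depends on $T$ and $\|U^0\|_{\Hs^0}$.

In Sections \ref{sec:morrey}--\ref{sec:pathwise} we take $d=3$.

\subsection{Morrey spaces}\label{sec:morrey}
For $p\ge1$ and $\gamma>0$, define
$$
[g]_{p,\gamma}:=\sup_{x\in\T^3,\ 0<r\le1}r^\gamma\Big(\fint_{B_r(x)}|g|^p\Big)^{1/p},\qquad
Ig(x):=\int_{\T^3}\frac{|g(y)|}{|x-y|^2}\,\d y.
$$
The norm $[g]_{p,\gamma}$ is non-decreasing in $p$ and non-increasing in $\gamma$, and $[g]_{p,3/p}\le C\|g\|_{L^p}$. By (G2), $|\nabla Gg|\le CIg$.

The energy controls $[\nabla u]_{2,3/2}$, and the scale-invariant norm is $[\nabla u]_{2,1}$. We shall bound the subcritical norm $[\nabla u]_{2,3/4}$. The following inequalities are of classical type \cite{Ada,Pee}. We include proofs because the dependence on $p$ in (a) matters.

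\begin{lem}\label{lem:morrey}
Let $P$ be $D^2G$ or $\nabla G\dv$. There is a constant $C$ such that:
\begin{itemize}
\item[(a)] $[Pg]_{p,\gamma}\le C(p-1)^{-1}[g]_{p,\gamma}$ for $1<p\le2$ and $\frac12\le\gamma\le2$;
\item[(b)] $[Ig]_{9/4,3/4}\le C[g]_{1,7/4}$;
\item[(c)] $\|I(w^2)\|_{L^4}\le C[w]_{2,5/8}^2$;
\item[(d)] $\|I(wg)\|_{L^4}\le C[w]_{2,3/4}\|g\|_{L^4}$;
\item[(e)] $\|wg\|_0\le C[w]_{2,3/4}\|g\|_1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Fix a ball $B_r$, and split $g$ into its parts inside and outside the concentric ball $B_{2r}$. Apply (G3) to the first part. By (G2), the image of the second part is bounded on $B_r$ by
$$
C\sum_{n\ge1,\ 2^nr\le1}\fint_{B_{2^{n+1}r}}|g|\le Cr^{-\gamma}[g]_{p,\gamma}.
$$

(b) Let $A_\rho g(x):=\fint_{B_\rho(x)}|g|$. Then $Ig\le C\sum_\rho\rho A_\rho g$, summed over dyadic $\rho\le1$. Normalise $[g]_{1,7/4}=1$, so that $A_\rho g\le\rho^{-7/4}$. The terms with $\rho>r$ add up to at most $Cr^{-3/4}$. For $\rho\le r$, Fubini's theorem gives $\fint_{B_r}A_\rho g\le Cr^{-7/4}$, and so
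$$
\rho\Big(\fint_{B_r}(A_\rho g)^{9/4}\Big)^{4/9}\le C\rho\,\big(\rho^{-7/4}\big)^{5/9}\big(r^{-7/4}\big)^{4/9}=C\rho^{1/36}r^{-7/9}.
$$
These terms also add up to at most $Cr^{-3/4}$.

(c) Normalise $[w]_{2,5/8}=1$. Then $A_\rho(w^2)\le\rho^{-5/4}$ and $\|A_\rho(w^2)\|_{L^1}\le1$. Hence $\rho\|A_\rho(w^2)\|_{L^4}\le\rho^{1/16}$, which is summable.

(d) Since $\int_{B_\rho}w^2\le C\rho^{3/2}[w]_{2,3/4}^2$, a dyadic decomposition gives
\begin{equation}\label{eq:weight}
\sup_x\int|x-y|^{-5/4}w(y)^2\,\d y\le C[w]_{2,3/4}^2.
\end{equation}
By the Cauchy--Schwarz inequality,
$$
I(wg)(x)^2\le C[w]_{2,3/4}^2\int|x-y|^{-11/4}g(y)^2\,\d y.
$$
The kernel is integrable, so Young's inequality in $L^2$ gives (d).

(e) Set $H:=|g|+|\nabla g|$. From $g=J^{-2}(g-\dv\nabla g)$ we get $|g|\le CIH$. By the Cauchy--Schwarz inequality, $g(x)^2\le C\int|x-y|^{-5/4}H(y)^2\,\d y$. Multiply by $w(x)^2$, integrate in $x$ and use \eqref{eq:weight}.
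\end{proof}

\subsection{Non-concentration of kinetic energy}
The term $\A(v^2)$ in \eqref{eq:local} does not affect the total energy, but it controls how long kinetic energy can remain near a point. Constants in this subsection depend on $T$ and $\|U^0\|_{\Hs^1}$.

\begin{lem}\label{lem:occupation}
For every integer $n\ge1$,
$$
\sup_{x_0\in\T^3}\Ex\Big(\int_0^\theta\int_{\T^3}\frac{v^2}{|x-x_0|^{15/8}}\,\d x\,\d t\Big)^n\le C_n.
$$
\end{lem}

\begin{proof}
Let $g:=|x-x_0|^{-15/8}$ and $\omega:=Gg$. By (G2),
$$
|\omega|\le C,\qquad|\nabla\omega|\le C|x-x_0|^{-7/8},\qquad\text{and hence}\quad|\nabla\omega|^2\le Cg.
$$
Set $O(t):=\int_0^t\int gv^2\,\d x\,\d t'$. We test \eqref{eq:local} against $\omega$ and use $\int\omega\,\A(v^2)=\int gv^2$. This gives
\begin{align*}
\tfrac12O(t)={}&\int\omega\big(e(0)-e(t)\big)\,\d x+\int_0^t\int\omega\big(\tfrac12v^2-\nu|\nabla v|^2\big)\,\d x\,\d t'\\
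&-\int_0^t\int v\,a(u)[\nabla u,\nabla\omega]\,\d x\,\d t'-\mu(t),
\end{align*}
where $\mu(t):=\frac12\sum_k\int_0^t\int v^2\sigma_k\cdot\nabla\omega\,\d x\,\d W_k$.

By \eqref{eq:ebound}, the first line on the right is bounded by $C$, and the next integral is bounded by $CO(t)^{1/2}$. The quadratic variation of $\mu$ satisfies
$$
\langle\mu\rangle_t\le C\int_0^t\|v\|_0^2\,\|v\nabla\omega\|_0^2\,\d t'\le CO(t).
$$
Let $\theta'$ be the minimum of $\theta$ and the first time that $O$ reaches a given level. The BDG inequality gives $\Ex\,O(\theta')^n\le C_n+C_n\Ex\,O(\theta')^{n/2}$. Absorb the last term, and let the level tend to infinity.
\end{proof}

Define the vector-valued martingale $M(t):=\sum_k\int_0^t\sigma_kv\,\d W_k$. Applying $G$ to the second equation in \eqref{eq:ito} and integrating in time, we obtain \eqref{eq:reduced} with
\begin{equation}\label{eq:Z}
Z:=u^0+G(u-u^0-v+v^0)+G\dv M.
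\end{equation}
By \eqref{eq:reduced}, $Z$ is adapted and has continuous paths in $H^5$.

\begin{prop}\label{prop:Z}
We have $\Ex\sup_{[0,\theta]}[\nabla Z]_{2,5/8}\le C$.
\end{prop}

\begin{proof}
By \eqref{eq:ebound} and (G1), the first two terms of \eqref{eq:Z} are bounded in $H^2\hookrightarrow W^{1,6}$. So Lemma \ref{lem:morrey}(a) gives $[\nabla Z]_{2,5/8}\le C+C[M]_{2,5/8}$.

Let $\mathcal{D}_j$ be the set of the $8^j$ dyadic cubes of side $2^{-j}$. A ball of radius comparable to $2^{-j}$ is covered by boundedly many of these. Therefore
$$
[M]_{2,5/8}^2\le C\sup_{j\ge0}\ \max_{Q\in\mathcal{D}_j}2^{7j/4}\|M\|_{L^2(Q)}^2.
$$
For $Q\in\mathcal{D}_j$, apply the BDG inequality in the Hilbert space $L^2(Q)$, and then Lemma \ref{lem:occupation} at the centre of $Q$:
$$
\Ex\sup_{[0,\theta]}\|M\|_{L^2(Q)}^{2n}\le C_n\Ex\Big(\int_0^\theta\int_Qv^2\,\d x\,\d t\Big)^n\le C_n2^{-15jn/8}.
$$
Summing over all cubes, we find
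$$
\Ex\sup_{[0,\theta]}[M]_{2,5/8}^{2n}\le C_n\sum_{j\ge0}2^{j(3-n/8)}.
$$
The series converges for $n=32$.
\end{proof}

\subsection{A pathwise bound}\label{sec:pathwise}
The next result is deterministic. It is the only place where \eqref{eq:BV} is used.

\begin{prop}\label{prop:pathwise}
For all $R,T>0$ there is a finite number $\Psi(R,T)$ with the following property. If $t_*\le T$, if $u,Z\in C([0,t_*];H^5)$ satisfy \eqref{eq:reduced}, and if $\sup_{[0,t_*]}[\nabla Z]_{2,5/8}\le R$, then
$$
\sup_{[0,t_*]}[\nabla u]_{2,3/4}\le\Psi(R,T).
$$
\end{prop}

\begin{proof}
We write $a$ and $a'$ for $a(u)$ and $a'(u)$. In this proof $C$ depends only on the coefficient $a$ and the fields $\sigma_k$. It is independent of $R$, $T$ and the parameter $\ep$ below.

\smallskip
\emph{Step 1: Removing the rough part.}
Define $z_1$ and then $z_2$ by the linear equations
\begin{align*}
z_1(t)&=Z(t)+\int_0^tG\dv(a\nabla z_1)\,\d t',\\
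z_2(t)&=\int_0^tG\Big(\dv(a\nabla z_2)-a'[\nabla z_1,\nabla z_2]-\tfrac12a'[\nabla z_1,\nabla z_1]\Big)\,\d t'.
\end{align*}
The operators acting on the unknowns are bounded on $H^5$ and continuous in time. So both equations have unique solutions in $C([0,t_*];H^5)$.

Since $a$ is bounded, Lemma \ref{lem:morrey}(a) and Gronwall's inequality give $[\nabla z_1]_{2,5/8}\le R_0:=Re^{CT}$. Next, (G3) and Lemma \ref{lem:morrey}(c) and (d) give
$$
\|\nabla z_2(t)\|_{L^4}\le C\int_0^t\Big((1+R_0)\|\nabla z_2\|_{L^4}+R_0^2\Big)\,\d t'.
$$
Set $z:=z_1+z_2$. By Gronwall's inequality, there is an $R_1=R_1(R,T)\ge16$ such that
\begin{equation}\label{eq:zbound}
[\nabla z]_{2,3/4}+\|\nabla z_2\|_{L^4}^2\le R_1\qquad\text{on }[0,t_*].
\end{equation}

\smallskip
\emph{Step 2: The equation for the remainder.}
Set $y:=u-z$ and $q:=\A y$. Then $y\in C^1([0,t_*];H^5)$ and $y(0)=0$. Using $\nabla u=\nabla y+\nabla z$ and the symmetry of $a'$, we find
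\begin{align*}
\Nl(u)-\dv(a\nabla z)&=a:D^2y+a'[\nabla u,\nabla y]-\tfrac12a'[\nabla u,\nabla u]\\
&=a:D^2y+\tfrac12a'[\nabla y,\nabla y]-\tfrac12a'[\nabla z,\nabla z].
\end{align*}
Subtracting the equations for $z_1$ and $z_2$ from \eqref{eq:reduced} therefore leaves
\begin{equation}\label{eq:q}
\pd_tq=a:D^2y+\tfrac12a'[\nabla y,\nabla y]-\tfrac12a'[\nabla z_2,\nabla z_2].
\end{equation}

Let $0<\ep\le1/R_1$, $p:=1+\ep$, and $X=X_\ep(t):=[q(t)]_{p,7/4}$. Since $y=Gq$, Lemma \ref{lem:morrey}(a) and (b) give
\begin{equation}\label{eq:ybound}
[D^2y]_{p,7/4}\le C\ep^{-1}X,\qquad[\nabla y]_{9/4,3/4}\le CX.
\end{equation}
By \eqref{eq:zbound}, also
\begin{equation}\label{eq:source}
\big[|\nabla z_2|^2\big]_{p,7/4}\le C\|\nabla z_2\|_{L^4}^2\le C\ep^{-1}.
\end{equation}

\smallskip
\emph{Step 3: The quadratic term is almost linear.}
We claim that
\begin{equation}\label{eq:almostlinear}
\big[|a'(u)|\,|\nabla y|^2\big]_{p,7/4}\le C\ep^{-1}(1+X)^{1+\ep}.
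\end{equation}
Let $\beta(\xi):=\int_0^\xi|a'(\xi')|\,\d\xi'$. This function is $C^1$, and it is bounded by \eqref{eq:BV}. The vector field $F:=|\nabla y|^{2\ep}\nabla y$ is $C^1$, with $|\dv F|\le C|\nabla y|^{2\ep}|D^2y|$. Since $\nabla y=\nabla u-\nabla z$,
$$
|a'(u)|\,|\nabla y|^{2p}=\nabla\big(\beta(u)\big)\cdot F-|a'(u)|\,\nabla z\cdot F.
$$
Fix a ball $B_r$ with $r\le1$. Take a Lipschitz cut-off $0\le\chi\le1$ that equals one on $B_r$, vanishes outside $B_{2r}$, and satisfies $|\nabla\chi|\le1/r$. Multiply the last identity by $\chi$ and integrate its first term by parts. As $|a'|^p\le\kappa|a'|$, we obtain
$$
\fint_{B_r}\big(|a'(u)||\nabla y|^2\big)^p\le C\fint_{B_{2r}}\Big(|\nabla y|^{2\ep}|D^2y|+\big(r^{-1}+|\nabla z|\big)|\nabla y|^{1+2\ep}\Big).
$$
Because $\ep\le\frac1{16}$, both $2p$ and $2+4\ep$ are at most $\frac94$. So H\"older's inequality, \eqref{eq:zbound} and \eqref{eq:ybound} give
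\begin{align*}
\fint_{B_{2r}}|\nabla y|^{2\ep}|D^2y|
&\le\Big(\fint_{B_{2r}}|\nabla y|^{2p}\Big)^{\ep/p}\Big(\fint_{B_{2r}}|D^2y|^p\Big)^{1/p}\\
&\le C\big(r^{-3/4}X\big)^{2\ep}\,\ep^{-1}r^{-7/4}X,\\
\fint_{B_{2r}}\big(r^{-1}+|\nabla z|\big)|\nabla y|^{1+2\ep}
&\le C\big(r^{-1}+R_1r^{-3/4}\big)\big(r^{-3/4}X\big)^{1+2\ep}.
\end{align*}
Since $R_1\le\ep^{-1}$ and $r\le1$, each of these is at most
$$
C\ep^{-1}r^{-7/4-3\ep/2}X^{1+2\ep}\le C\ep^{-1}r^{-7p/4}X^{1+2\ep}.
$$
Taking $p$th roots and using $(1+2\ep)/p\le1+\ep$ proves \eqref{eq:almostlinear}.

\smallskip
\emph{Step 4: Iteration in time.}
By \eqref{eq:q}--\eqref{eq:almostlinear}, there is a $C_*$, independent of $\ep$, $R$ and $T$, such that for $0\le t_0\le t\le t_*$,
$$
X_\ep(t)\le X_\ep(t_0)+\frac{C_*}\ep\int_{t_0}^t(1+X_\ep)^{1+\ep}\,\d t'.
$$
The function $X_\ep$ is continuous. Comparison with the corresponding differential equation gives
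\begin{equation}\label{eq:bihari}
(1+X_\ep(t))^{-\ep}\ge(1+X_\ep(t_0))^{-\ep}-C_*(t-t_0).
\end{equation}
The factor $\ep^{-1}$ has disappeared, so we can advance by a fixed time step.

Set $\delta:=1/(4C_*)$, $\ep_0:=1/R_1$ and $K_0:=1$. Given $\ep_n$ and $K_n$, choose $\ep_{n+1}\in(0,\ep_n]$ with $K_n^{\ep_{n+1}}\le2$, and set $K_{n+1}:=4^{1/\ep_{n+1}}$. These numbers depend only on $R$ and $T$.

Suppose that $n\delta\le t_*$ and $1+X_{\ep_n}(n\delta)\le K_n$. This holds for $n=0$ because $q(0)=0$. Since $X_{\ep_{n+1}}\le X_{\ep_n}$, inequality \eqref{eq:bihari} gives
$$
(1+X_{\ep_{n+1}}(t))^{-\ep_{n+1}}\ge\tfrac12-\tfrac14\qquad\text{for }t\in[n\delta,(n+1)\delta]\cap[0,t_*].
$$
Thus $1+X_{\ep_{n+1}}\le K_{n+1}$ on this interval, and the induction continues. At most $T/\delta+1$ steps cover $[0,t_*]$. By \eqref{eq:ybound}, $[\nabla y]_{2,3/4}$ is bounded in terms of $R$ and $T$. Together with \eqref{eq:zbound}, this proves the proposition.
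\end{proof}

\subsection{Bounds in Sobolev spaces}
We return to $d\in\{2,3\}$.

\begin{prop}\label{prop:apriori}
For each integer $j$ with $1\le j\le s$ and each $\eta>0$, there is a $K$ such that
$$
\Prob\Big(\sup_{[0,\theta]}\|U\|_{\Hs^j}\ge K\Big)\le\eta.
$$
Apart from $a$ and the $\sigma_k$, the number $K$ depends only on $j$, $\eta$, $T$ and an upper bound for $\|U^0\|_{\Hs^j}$.
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:corrected} at level $j$, with $(\phi,\psi)=(u,v)$, $f=\Nl(u)$, $\pd_tf=\Nl'(u)v$ and $h=0$. Its regularity hypotheses follow from $s$-regularity and Lemma \ref{lem:N}(i). It suffices to verify \eqref{eq:hyp} up to a stopping time $\theta'\le\theta$ with $\Prob(\theta'<\theta)\le\eta/2$. Markov's inequality then gives the claim.

\smallskip
\emph{Step 1: $j=1$.}
Here $Y=\|u\|_2^2+\|v\|_1^2$. Set $\zeta:=J^2Gv$. By (G1), $\|\zeta\|_i\le C\|v\|_i$ for $i=0,1$. We have
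$$
\|f\|_0\le C\|u\|_2+C\big\||\nabla u|^2\big\|_0,\qquad\langle Gv,\pd_tf\rangle_1=\langle\Nl'(u)v,\zeta\rangle_0.
$$
In view of \eqref{eq:hessbound}, condition \eqref{eq:hyp} follows from
\begin{equation}\label{eq:multiplier}
\|g\nabla u\|_0^2\le CY\qquad\text{for }g\in\{v,\zeta,\pd_1u,\dots,\pd_du\}.
\end{equation}
Each such $g$ satisfies $\|g\|_1\le CY^{1/2}$ and, by \eqref{eq:ebound}, $\|g\|_0\le C$.

If $d=2$, Ladyzhenskaya's inequality gives
$$
\|g\nabla u\|_0^2\le\|g\|_{L^4}^2\|\nabla u\|_{L^4}^2\le C\|g\|_0\|g\|_1\|u\|_1\|u\|_2\le CY,
$$
so we may take $\theta'=\theta$.

If $d=3$, use Proposition \ref{prop:Z} to choose $R>[\nabla u^0]_{2,5/8}$ with
$$
\Prob\Big(\sup_{[0,\theta]}[\nabla Z]_{2,5/8}\ge R\Big)\le\eta/2.
$$
Let $\theta'$ be the minimum of $\theta$ and the first time that $[\nabla Z]_{2,5/8}$ reaches $R$. By Proposition \ref{prop:pathwise}, $[\nabla u]_{2,3/4}\le\Psi(R,T)$ on $[0,\theta']$. Lemma \ref{lem:morrey}(e) now gives \eqref{eq:multiplier} on this interval.

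\smallskip
\emph{Step 2: $j\ge2$.}
By induction, there is a $K'>\|u^0\|_j$ such that $\|u\|_j$ reaches $K'$ on $[0,\theta]$ with probability at most $\eta/2$. Let $\theta'$ be the minimum of $\theta$ and this hitting time. On $[0,\theta']$, Lemma \ref{lem:N}(i) gives
$$
\|f\|_{j-1}+\|\pd_tf\|_{j-2}\le C_{K'}\big(\|u\|_{j+1}+\|v\|_j\big).
$$
By Remark \ref{rem:hyp}, this implies \eqref{eq:hyp}.
\end{proof}

\section{Existence and uniqueness of pathwise solutions}\label{sec:existence}

\subsection{Pathwise uniqueness and stability}

\begin{prop}\label{prop:stability}
Let $U_i=(u_i,v_i)$, $i=1,2$, be solutions on $[0,\theta]$, $\theta\le T$, with viscosities $\nu_i\in[0,1]$ and data $U_i^0$.
\begin{itemize}
\item[(i)] If $\nu_1=\nu_2$ and $U_1^0=U_2^0$, then a.s.\ $U_1=U_2$ on $[0,\theta]$.
\item[(ii)] If both solutions are $4$-regular and $\|U_i\|_{\Hs^1}\le K$ on $[0,\theta]$, then
$$
\Ex\sup_{[0,\theta]}\|U_1-U_2\|_{\Hs^1}^2\le C_{K,T}\Big(\|U_1^0-U_2^0\|_{\Hs^1}^2+|\nu_1-\nu_2|^2\,\Ex\int_0^\theta\|v_2\|_3^2\,\d t\Big).
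$$
\end{itemize}
\end{prop}

\begin{proof}
After stopping, we may assume in (i) as well that $\|U_i\|_{\Hs^1}\le K$. The difference $(\phi,\psi):=U_1-U_2$ solves the system in Proposition \ref{prop:corrected}, with viscosity $\nu_1$ and
$$
f=\Nl(u_1)-\Nl(u_2),\qquad h=(\nu_1-\nu_2)\Delta v_2.
$$
We take $s=0$ for (i) and $s=1$ for (ii). In either case $f\in C^1([0,\theta];H^{s-1})$, with
$$
\pd_tf=\Nl'(u_1)\psi+\big(\Nl'(u_1)-\Nl'(u_2)\big)v_2.
$$
For (ii) this is the chain rule. For (i) it follows by mollifying $u_i$ in $x$, since $u\mapsto\Nl'(u)$ is continuous from $H^2$ to $\mathcal{L}(H^1,H^{-1})$ by Lemma \ref{lem:N}(ii).

By Lemma \ref{lem:N},
$$
\|f\|_{s-1}\le C_K\|\phi\|_{s+1},\qquad\|\pd_tf\|_{s-2}\le C_K\big(\|\psi\|_s+\|\phi\|_{s+1}\|v_2\|_1\big).
$$
Both claims now follow from Remark \ref{rem:hyp} and Proposition \ref{prop:corrected}.
\end{proof}

\subsection{The viscous equation}
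We use the following special case of the Krylov--Rozovskii theorem \cite[Theorem 4.2.4]{LR}. Let $V\subset H\subset V^*$ be a Gelfand triple of separable Hilbert spaces. Let $\mathsf{A}:V\to V^*$ and $\mathsf{B}_k:V\to H$ be Lipschitz maps vanishing at $0$. Suppose that, for some $C,c_0>0$ and all $U,U'\in V$,
\begin{equation}\label{eq:monotone}
\begin{aligned}
2\langle\mathsf{A}(U)-\mathsf{A}(U'),U-U'\rangle&+\sum_k\|\mathsf{B}_k(U)-\mathsf{B}_k(U')\|_H^2\\
&\le C\|U-U'\|_H^2-c_0\|U-U'\|_V^2.
\end{aligned}
\end{equation}
Then, for each initial value in $H$, the equation $\d U=\mathsf{A}(U)\,\d t+\sum_k\mathsf{B}_k(U)\,\d W_k$ has a unique adapted solution with paths in $C([0,T];H)\cap L^2(0,T;V)$ for every $T$.

\begin{prop}\label{prop:viscous}
If $\nu\in(0,1]$ and $U^0$ is smooth, then \eqref{eq:ito} has a global solution with paths in $C([0,\infty);\Hs^s)$ for every $s$.
\end{prop}

\begin{proof}
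Fix an integer $s\ge4$ and $R>\|u^0\|_{s+1}$. Let $\pi_R$ be the radial retraction of $H^{s+1}$ onto its ball of radius $R$. By Lemma \ref{lem:N}(i), $\Nl\circ\pi_R$ is globally Lipschitz from $H^{s+1}$ to $H^{s-1}$. Take $H=\Hs^s$, $V=H^{s+1}\times H^{s+1}$, and
$$
\mathsf{A}(u,v):=\big(v,\ \Nl(\pi_Ru)+v-\A v\big),\qquad\mathsf{B}_k(u,v):=(0,L_kv).
$$
For $U-U'=(\phi,\psi)$, Lemma \ref{lem:comm} bounds the left side of \eqref{eq:monotone} by
$$
C_R\|\phi\|_{s+1}\|\psi\|_{s+1}+C\|\psi\|_s^2-2\nu\|\nabla\psi\|_s^2.
$$
By Young's inequality, \eqref{eq:monotone} holds with $c_0=\nu$ and with $C$ depending on $R$ and $\nu$.

Let $\theta_R$ be the first time that the resulting solution has $\|u\|_{s+1}=R$. On $[0,\theta_R\wedge T]$ it is an $s$-regular solution of \eqref{eq:ito}. By Proposition \ref{prop:stability}(i), these solutions are consistent and $\theta_R$ is non-decreasing in $R$. By Proposition \ref{prop:apriori}, $\Prob(\theta_R\le T)\to0$ as $R\to\infty$, for each $T$. We thus obtain a global solution with continuous paths in $\Hs^s$. By uniqueness, it does not depend on $s$.
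\end{proof}

\subsection{The inviscid limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniqueness is Proposition \ref{prop:stability}(i). Fix $T$. Let $U_1,U_2$ be smooth global solutions with viscosities $\nu_1,\nu_2\in[0,1]$, and let $\eta,\delta>0$. We stop when one of $\|U_1\|_{\Hs^1}$, $\|U_2\|_{\Hs^1}$ and $\|U_2\|_{\Hs^3}$ reaches the level given for it by Proposition \ref{prop:apriori} with probability $\eta/3$. Then Proposition \ref{prop:stability}(ii) gives
\begin{equation}\label{eq:cauchy}
\Prob\Big(\sup_{[0,T]}\|U_1-U_2\|_{\Hs^1}>\delta\Big)\le\eta+\frac{C_1\|U_1^0-U_2^0\|_{\Hs^1}^2+C_2|\nu_1-\nu_2|^2}{\delta^2}.
\end{equation}
Here $C_1$ depends on $\eta$, $T$ and a bound for the $\Hs^1$ norms of the data. The constant $C_2$ depends also on $\|U_2^0\|_{\Hs^3}$.

\smallskip
\emph{Step 1: Smooth data.}
Fix a smooth $U^0$, and let $U^\nu$ be the solutions of Proposition \ref{prop:viscous}. By \eqref{eq:cauchy}, they are Cauchy in probability in $C([0,T];\Hs^1)$ as $\nu\downarrow0$. By Proposition \ref{prop:apriori}, they are bounded in probability in $C([0,T];\Hs^s)$ for every $s$. By interpolation, they converge in probability in each of these spaces.

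Convergence in probability in $C([0,T];\Hs^1)$ suffices to pass to the limit in \eqref{eq:ito}. Indeed, $\Nl:H^2\to L^2$ is continuous, and the It\^o integrals converge in probability because their integrands do so in $C([0,T];L^2)$. As $T$ is arbitrary, the limit is a smooth global solution for $\nu=0$. This proves (i). In particular, \eqref{eq:energy} and \eqref{eq:cauchy} apply to these inviscid solutions.

\smallskip
\emph{Step 2: General data.}
For smooth $U^0$ we now have a map $(\nu,U^0)\mapsto U$. It takes values in the complete metric space of adapted processes with paths in $C([0,T];\Hs^1)$, under convergence in probability. By \eqref{eq:cauchy}, the map is continuous in $\nu\in[0,1]$ for fixed $U^0$. It is also uniformly continuous in $U^0$ on $\Hs^1$-bounded sets, uniformly in $\nu$. Hence it extends to a jointly continuous map on $[0,1]\times\Hs^1$.

As in Step 1, the extension solves \eqref{eq:ito}, and \eqref{eq:energy} passes to the limit. By uniqueness, the solutions for different $T$ agree. This proves existence, (ii) and (iii).
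\end{proof}

\section{Absence of wave-breaking}\label{sec:breaking}

We now drop Assumption \ref{as:a}.

\begin{proof}[Proof of Theorem \ref{thm:nobreak}]
For each integer $n>\|u^0\|_{L^\infty}$, choose $\varphi_n\in C_c^\infty(\R)$ with $\varphi_n(\xi)=\xi$ for $|\xi|\le n$. The coefficient $a_n:=a\circ\varphi_n$ is uniformly positive definite and is constant outside a compact set. So it satisfies Assumption \ref{as:a}, including \eqref{eq:BV}.

Let $(u_n,v_n)$ be the global solution given by Theorem \ref{thm:main} for $a_n$. Let $\tau_n$ be the first time that $\|u_n\|_{L^\infty}=n$. The equations with coefficients $a$ and $a_{n'}$, $n'\ge n$, all coincide while $\|u\|_{L^\infty}\le n$. By Proposition \ref{prop:stability}(i), the solutions $(u_n,v_n)$ are therefore consistent, and $\tau_n$ increases to a limit $\tau$. They define a solution $(u,v)$ of \eqref{eq:ito} on $[0,\tau)$, which is smooth in $x$ if the data are.

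On $\{\tau<\infty\}$, continuity in $L^\infty$ shows that the $\tau_n$ are strictly increasing, and $\|u(\tau_n)\|_{L^\infty}=n$. This is the stated blow-up criterion.

Finally, by Proposition \ref{prop:stability}(i), any solution with the same data agrees with $(u_n,v_n)$ up to $\tau_n$, as long as it exists. It therefore agrees with $(u,v)$, and it cannot be continued in $\Hs^1$ up to a finite $\tau$. Hence $(u,v)$ is the unique maximal solution.
\end{proof}

\end{document}
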